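\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\def\prf{\smallskip\noindent{\it Proof}. }
\def\trdeg{{\rm tr.deg}}
\def\rk{{\rm rk}}
\def\Spf{{\rm Spf}\,}
\def\Fr{{\rm Fr}}
\def\Ver{{\rm Ver}}
\def\Gal{{\rm Gal}}
\def\Aut{{\rm Aut}}
\def\Hom{{\rm Hom}}
\def\eps{\varepsilon}
\def\zee{{\mathbb Z}}
\def\rat{{\mathbb Q}}
\def\ffi{{\mathbb F}}
\def\Gm{{\mathbb G}_{\rm m}}
\def\calg{{\mathcal G}}
\def\calh{{\mathcal H}}
\def\calj{{\mathcal J}}
\def\calk{{\mathcal K}}
\def\calo{{\mathcal O}}
\def\calr{{\mathcal R}}
\def\cals{{\mathcal S}}
\def\calv{{\mathcal V}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Jets, descent and the Ax--Schanuel inequality in positive
characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper extends to positive characteristic the theorem of Ax on the
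intersection of an algebraic variety with a formal subgroup of an
algebraic group, with no restriction on either group. We first prove a
descent result for cocycles with values in a formal group, using a jet
argument from the study of canonical bases. Besides Ax's theorem, it
yields Ax--Schanuel inequalities for the modular function modulo $p$ and
for the uniformisation of totally degenerate abelian varieties. In
particular, over a global function field, multiplicatively independent
Tate periods are algebraically independent.
\end{abstract}

\section*{Introduction}

In \cite{A1}, James Ax proves Schanuel's conjecture for power series in
characteristic $0$. In \cite{A2} he isolates the geometric reason behind
it: inside an algebraic group, an algebraic variety and a formal
subgroup can have an intersection of excessive dimension only because of
a proper algebraic subgroup. There is no exponential map in
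characteristic $p$, but non-algebraic formal subgroups abound. For
instance, two abelian varieties with the same Newton polygon have
isogenous formal groups. Ax's proof does not carry over, because it ends
by showing that certain functions are killed by a derivation, and in
characteristic $p$ this does not make them constant. The problem of
extending the theorem was taken up by Piotr Kowalski \cite{K1},
\cite{K2}, who solved it under additional hypotheses recalled below.

We solve it in general, and then apply the method to groups which vary
with the parameters. Throughout, $C$ is an algebraically closed field of
characteristic $p>0$.

\medskip\noindent
{\bf Theorem \ref{ax}}. Let $G$ be a connected algebraic group over $C$,
$\calh$ a formal subgroup of $\hat G$, and $\calk$ an integral closed
formal subscheme of $\calh$, with Zariski closure $V$ in $G$. If
$$\dim\calk>\dim V+\dim\calh-\dim G,$$
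then $V$ is contained in a proper algebraic subgroup of $G$.

\medskip
Here are two of the applications. Let $J(q)=q^{-1}+744+196884q+\cdots$
be the expansion of the modular invariant, read modulo $p$. The rank
$\rk(x)$ of a tuple $x$ of power series is defined in \ref{rank}. It is
at least the rank of the Jacobian matrix, and it is positive as soon as
$x$ is not constant.

\medskip\noindent
{\bf Theorem \ref{modular}} (for power series). Let
$q_1,\ldots,q_m\in C[[t_1,\ldots,t_r]]$ be non-zero series without
constant term, such that $q_i^a\neq q_j^b$ for all $i\neq j$ and all
positive integers $a,b$. Then
$$\trdeg\bigl(C(q_1,\ldots,q_m,J(q_1),\ldots,J(q_m))/C\bigr)\geq
m+\rk(q_1,\ldots,q_m).$$

This is a counterpart of the theorem of Jonathan Pila and Jacob
Tsimerman \cite{PT}. As the elements of a local field of characteristic
$p$ are themselves Laurent series, results of this kind also have an
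arithmetic meaning. Thus \ref{modular} gives the function field analogue
of conjectures of Daniel Bertrand \cite{B} on values of $J$, see
\ref{bertrand}. We also obtain the algebraic independence of periods and
``logarithms'' of algebraic points:

\medskip\noindent
{\bf Corollary \ref{logs}}. Let $k$ be a global function field, and $A$
an abelian variety of dimension $g$ over $k$ with split totally toric
reduction at a place $v$. Let
$\pi:\Gm^g(k_v^{alg})\to A(k_v^{alg})$ be its uniformisation. Then any
multiplicatively independent family of coordinates of points of
$\pi^{-1}(A(k^{alg}))$ is algebraically independent over $k$.

\medskip
Our use of jets follows the work on the canonical base property. Anand
Pillay and Martin Ziegler \cite{PZ} recover the field of definition of a
variety from its jets at a point, which are linear spaces stable under
the operators at hand. Zo\'e Chatzidakis \cite{Ch} makes this work for
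difference fields of characteristic $p$. She also shows that a canonical
base is governed by the intersection of the two sets which it links
(\cite{Ch}, 2.1; see 2.7 for stabilisers in groups), and that it splits
into independent primary components (\cite{Ch}, 1.18). We apply the
jet argument to a germ which is not algebraic, the saturation by $\calh$
of the germ of $V$ at a generic point. Its jets show that, once
translated to the origin, it is defined over $C$. It is therefore the
same at all nearby points, and so is a group. The decomposition
has a loose linear analogue in section 3, where a relation between periods is
split according to the eigenvalues of Frobenius elements. The
proofs use no model theory.

\medskip
Section 1 sets up the notation and proves the descent result, Theorem
\ref{main}. Ax's theorem is deduced from it in section 2. Section 3
deals with periods of ordinary abelian varieties, and section 4 gives
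the applications to uniformisation and to $J$.

\medskip
We end with the relation to earlier work. Kowalski treats additive power
series in \cite{K1}. His main theorem in \cite{K2} concerns a formal map
into a commutative algebraic group of a restricted kind, and requires
this map to be a suitable limit of rational maps; see also the survey
\cite{K3}. The use of Hasse derivations for this problem is his, and for
finitely generated fields our Proposition \ref{kummer} is essentially
the toric case of his theorem. In characteristic $0$, Bl\'azquez-Sanz,
Casale, Freitag and Nagloo \cite{BCFN} derive Ax--Schanuel theorems from
a statement on connection forms, and our cocycles play the part of these
forms. Jos\'e Felipe Voloch \cite{V} proved that the period of a Tate
curve over a function field is transcendental, as is a parameter of an
algebraic point of infinite order. The first result is the analogue of
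the Mahler--Manin conjecture, proved in \cite{BDGP}. The idea of
comparing a period with a Kummer class on which Galois acts
non-trivially is Voloch's. As far as we know, the algebraic independence
statements above are new already for two Tate periods.

\section{Results on formal groups}

\begin{para}\label{sett}{\bf Setting}. We write $M^s$ and $M^{alg}$ for
the separable and algebraic closures of a field $M$. A {\em Hasse field}
is a field $L\supseteq C$ together with a $C$-algebra homomorphism
$$\Theta:L\to L[[\eps]],\qquad
\Theta(a)=\sum_\alpha\partial_\alpha(a)\eps^\alpha,\qquad
\eps=(\eps_1,\ldots,\eps_r),$$
such that $\partial_0={\rm id}$, and $\Theta(a)=a$ only for $a\in C$.

By Hensel's lemma, $\Theta$ extends uniquely to any separable algebraic
extension of $L$, and the result is again a Hasse field. Indeed, let
$\Theta(a)=a$, and let $P$ be the monic minimal polynomial of $a$ over
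$L$. For $\alpha\neq0$, the polynomial $\partial_\alpha P$ vanishes at
$a$ and has smaller degree than $P$, so it is $0$. Hence $P$ has its
coefficients in $C$, and $a\in C$.
\end{para}

\begin{para}\label{examples}{\bf Examples}. Let $t=(t_1,\ldots,t_r)$.
\begin{enumerate}
\item The fields $C(t)$ and ${\rm Frac}\,C[[t]]$ are Hasse fields for
$\Theta(f)=f(t+\eps)$. Indeed, an identity
$a(t+\eps)b(t)=a(t)b(t+\eps)$ forces the series $a$ and $b$ to be
proportional.
\item So is the field of series $\sum_{d\geq d_0}f_d$, where
$f_d\in C(t)$ is homogeneous of degree $d$, with the $\partial_\alpha$
acting term by term. It contains $C[[t]]$, and is complete for the
valuation given by the lowest degree. For $r=1$ it is $C((t))$.
\end{enumerate}
\end{para}

\begin{para}\label{rank}{\bf Rank}. Let $L$ be a Hasse field and
$C\subseteq F\subseteq L$ a subfield. We let $\rk(F)$ be the height of
the ideal of $L^{alg}[[\eps]]$ generated by the elements $\Theta(a)-a$,
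$a\in F$. For a tuple $x$, we put $\rk(x)=\rk(C(x))$. The rank increases
with $F$, and is positive if $F\neq C$. The linear terms of the series
$\Theta(x_i)-x_i$ form the Jacobian matrix of $x$, so $\rk(x)$ is at
least the rank of this matrix.
\end{para}

\begin{para}\label{linear}{\bf Lemma}. Let $L$ be a Hasse field, and $W$
a subspace of $L^N$ which is stable under all $\partial_\alpha$. Then
$W$ has a basis in $C^N$.

\prf Let $w$ belong to the reduced echelon basis of $W$. If
$\alpha\neq0$, then $\partial_\alpha w$ lies in $W$ and has all its
pivot coordinates equal to $0$. Hence $\partial_\alpha w=0$.
\end{para}

\begin{para}\label{formal}{\bf Formal schemes}. A formal scheme over a
field $M$ will always be of the form
${\mathcal X}=\Spf\calo({\mathcal X})$, where $\calo({\mathcal X})$ is a
complete Noetherian local $M$-algebra with residue field $M$. Its
dimension is the Krull dimension of this ring. Its points with values in
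a complete local $M$-algebra $R$ are the local $M$-homomorphisms
$\calo({\mathcal X})\to R$. Products and extensions of scalars are
completed. The {\em image} of a morphism is the closed formal subscheme
defined by the kernel of the map on rings, and the morphism is {\em
dominant} if this kernel is $0$. We need three standard facts (see
\cite{M}, \S 8 and Theorem 15.1).
\begin{enumerate}
\item A dominant morphism remains dominant after extending scalars, or
after taking the product with a formal scheme. Indeed, by Chevalley's
lemma a local map $R\to R'$ of complete Noetherian local rings is
injective if and only if each power of ${\mathfrak m}_R$ contains the
preimage of some power of ${\mathfrak m}_{R'}$. This is a condition on
maps of finite-dimensional vector spaces, and it survives tensoring over
$M$.
\item A morphism whose closed fibre has dimension $0$ is finite. Its
image then has the same dimension as its source.
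\item If $R\to R'$ is a local map of Noetherian local rings, then
$\dim R'\leq\dim R+\dim R'/{\mathfrak m}_RR'$.
\end{enumerate}
A {\em formal group} is a group object among formal schemes over $C$. It
need not be commutative or reduced. Formal subgroups are closed, and are
defined over $C$. Algebraic groups are smooth, and $\hat G$ denotes the
completion of $G$ at the identity.
\end{para}

\begin{para}\label{cocycle}{\bf Cocycles}. Let $F$ be a separable
algebraic extension, possibly infinite, of $C(u)$, where
$u=(u_1,\ldots,u_n)$ is algebraically independent over $C$. As $C$ is
perfect, any finitely generated extension of $C$ has this form, and so
does its separable closure. Let $\tau_\xi:F\to F[[\xi]]$ be the Taylor
map, that is, the Hasse field structure with $\tau_\xi(u)=u+\xi$. By
uniqueness in Hensel's lemma, applying $\tau_\xi$ to the coefficients of
$\tau_\eta(a)$ gives $\tau_{\xi+\eta}(a)$.

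Let $\calg$ be a formal group. A {\em cocycle on $F$ with values in
$\calg$} is a point $\psi\in\calg(F[[\xi]])$ such that
\begin{equation}\label{coc}
\psi(\xi+\eta)=\psi(\xi)\cdot\psi^{\tau_\xi}(\eta)
\quad\hbox{in }\calg(F[[\xi,\eta]]).
\end{equation}
Here and below, a superscript indicates a map applied to coefficients.
For example, if $G$ is an algebraic group over $C$ and $x\in G(F)$, then
$x^{-1}\tau_\xi(x)$ is a cocycle with values in $\hat G$.

Suppose that $F$ is a subfield of a Hasse field $(L,\Theta)$. We do not
assume that $F$ is stable under the $\partial_\alpha$, nor that $L/F$ is
separable. Put $\delta=\Theta(u)-u$. Then
\begin{equation}\label{chain}
\Theta(a)=\tau_\xi(a)|_{\xi=\delta}\qquad\hbox{for all }a\in F,
\end{equation}
since both sides are homomorphisms $F\to L[[\eps]]$ which lift the
inclusion and agree on $C(u)$. In particular, the ideal which defines
$\rk(F)$ is generated by $\delta_1,\ldots,\delta_n$.
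\end{para}

\begin{para}\label{main}{\bf Theorem}. Let $F\subseteq L$ and $\delta$
be as in \ref{cocycle}. Let $\calg$ be a formal group, $\calh$ a normal
formal subgroup, and $\psi$ a cocycle on $F$ with values in $\calg$.
Assume that $\psi(\delta)\in\calh(L[[\eps]])$. Then there is a formal
subgroup $\calj$ of $\calg$ containing $\calh$, such that
$\psi\in\calj(F[[\xi]])$ and
$$\dim\calj-\dim\calh\leq\trdeg(F/C)-\rk(F).$$

\prf Let $\calv=\Spf F[[\xi]]$, and let $\calj'$ be the image of
$$\mu:\calh_F\times\calv\to\calg_F,\qquad(h,\xi)\mapsto h\psi(\xi).$$

\smallskip\noindent
{\bf Step 1}. $\calj'$ is defined over $C$.

Let ${\mathfrak a}\subset\calo(\calg_L)$ be the ideal of $\calj'_L$. By
\ref{formal}(1), it consists of those $f$ for which $f(h\psi(\eta))=0$
in $\calo(\calh_L)[[\eta]]$. Take such an $f$, and apply $\Theta$ to the
coefficients of this identity. Since $\calh$ and the group law are
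defined over $C$, we obtain
$$f^\Theta(h\psi^\Theta(\eta))=0\quad\hbox{in }
\calo(\calh_L)[[\eta,\eps]].$$
Putting $\xi=\delta$ in (\ref{coc}) and using (\ref{chain}) gives
$\psi^\Theta(\eta)=\psi(\delta)^{-1}\psi(\delta+\eta)$. As
$\psi(\delta)$ is a point of $\calh$, we may substitute $h\psi(\delta)$
for $h$ and $\eta-\delta$ for $\eta$. The identity becomes
$$\sum_\alpha\eps^\alpha(\partial_\alpha f)(h\psi(\eta))=0.$$
Thus $\mathfrak a$ is stable under all $\partial_\alpha$.

Let $\mathfrak m$ be the maximal ideal of $\calo(\calg)$. By Lemma
\ref{linear}, the image of $\mathfrak a$ in
$L\otimes_C\calo(\calg)/{\mathfrak m}^\nu$ equals
$L\otimes_C{\mathfrak b}_\nu$ for an ideal ${\mathfrak b}_\nu$ of
$\calo(\calg)/{\mathfrak m}^\nu$. Each ${\mathfrak b}_{\nu+1}$ maps onto
${\mathfrak b}_\nu$. Let ${\mathfrak b}=\varprojlim{\mathfrak b}_\nu$,
and let $\calj$ be the closed formal subscheme of $\calg$ which it
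defines. The ideals of $\calj'$ and $\calj_F$ agree modulo every power
of the maximal ideal, as this can be checked over $L$. Hence
$\calj'=\calj_F$. Clearly $\calh\subseteq\calj$ and
$\psi\in\calj(F[[\xi]])$.

\smallskip\noindent
{\bf Step 2}. $\calj$ is a subgroup.

Let $f\in\mathfrak b$. This time we apply $\tau_\xi$ to the coefficients
of the identity $f(h\psi(\eta))=0$, which holds over $F$. This does not
change $f$, so by (\ref{coc}) we get
$f(h\psi(\xi)^{-1}\psi(\xi+\eta))=0$. In other words, the morphism
$(h,\xi,\xi')\mapsto h\psi(\xi)^{-1}\psi(\xi')$ factors through
$\calj_F$. As $\calh$ is normal, so does the morphism which sends
$(h,\xi,h',\xi')$ to
$$(h\psi(\xi))^{-1}h'\psi(\xi')=
\bigl(\psi(\xi)^{-1}h^{-1}h'\psi(\xi)\bigr)\,\psi(\xi)^{-1}\psi(\xi').$$
By \ref{formal}(1), $\mu\times\mu$ is a dominant morphism to
$\calj_F\times\calj_F$. Hence $(a,b)\mapsto a^{-1}b$ maps
$\calj\times\calj$ into $\calj$.

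\medskip
It remains to bound $\dim\calj$. This needs some care, since the image
of a formal morphism can have larger dimension than its source. Consider
the closed formal subschemes
$$\Phi=\{\xi\in\calv\mid\psi(\xi)\in\calh\},\qquad
\calr=\{(\xi,\xi')\in\calv\times\calv\mid
\psi(\xi)^{-1}\psi(\xi')\in\calh\},$$
and put $e=\dim\Phi$. Recall that $n=\trdeg(F/C)=\dim\calv$.

\smallskip\noindent
{\bf Step 3}. $e\geq\rk(F)$ and $\dim\calr=n+e$.

By hypothesis, $\xi\mapsto\delta$ defines a local map
$\calo(\Phi)\to L^{alg}[[\eps]]$. Its closed fibre
$L^{alg}[[\eps]]/(\delta)$ has dimension $r-\rk(F)$, so
\ref{formal}(3) gives the first assertion.

For the second, use the coordinates $\xi$ and $\eta=\xi'-\xi$. By
(\ref{coc}), the ideal of $\calr$ is generated by the series
$f(\psi^{\tau_\xi}(\eta))$, for $f$ in the ideal of $\calh$. Consider
the continuous ring endomorphism of $F[[\xi,\eta]]$ which is $\tau_\xi$
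on $F$ and fixes $\xi$ and $\eta$. It induces the identity on the
associated graded ring, so it is an automorphism. It sends
$f(\psi(\eta))$ to $f(\psi^{\tau_\xi}(\eta))$. Hence the rings
$\calo(\Phi)[[\xi]]$ and $\calo(\calr)$ are isomorphic.

\smallskip\noindent
{\bf Step 4}. $\dim\calj=\dim\calh+n-e$.

By prime avoidance, there is a closed formal subscheme $\cals$ of
$\calv$, defined by $e$ equations, with $\dim\cals=n-e$ and
$\dim(\cals\cap\Phi)=0$. Let $\calr'=\calr\cap(\cals\times\calv)$. By
Step 3, $\dim\calr'\geq n$. The second projection $\calr'\to\calv$ has
closed fibre $\cals\cap\Phi$, so by \ref{formal}(2) its image has
dimension at least $n$. Since $F[[\xi]]$ is a domain of dimension $n$,
this projection is dominant. By \ref{formal}(1), so is
$$\calh_F\times\calr'\to\calj_F,\qquad(h,\xi,\xi')\mapsto h\psi(\xi').$$
Now $h\psi(\xi')=\bigl(h\psi(\xi')\psi(\xi)^{-1}\bigr)\psi(\xi)$, and on
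$\calh_F\times\calr'$ the first factor lies in $\calh$, by normality.
So this dominant morphism factors through the restriction
$\calh_F\times\cals\to\calj_F$ of $\mu$, which is therefore dominant.
The closed fibre of this restriction is given by $h=\psi(\xi)^{-1}$, and
is isomorphic to $\cals\cap\Phi$. By \ref{formal}(2),
$\dim\calj=\dim\calh+\dim\cals$.

Steps 3 and 4 give the inequality.
\end{para}

\section{Algebraic groups satisfy Ax's inequality}

In this section $G$ is a connected algebraic group over $C$. If $L$ is a
Hasse field and $x\in G(L)$, we put
$\ell(x)=x^{-1}\Theta(x)\in\hat G(L[[\eps]])$. We call $x$ {\em
non-degenerate} if it lies in no coset $cB$, with $c\in G(C)$ and $B$ a
proper algebraic subgroup of $G$ defined over $C$. We first check, by
another descent of jets, that the normality required in \ref{main} is
automatic.

\begin{para}\label{normal}{\bf Lemma}. Let $x\in G(L)$ be
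non-degenerate, and let $\calh$ be a formal subgroup of $\hat G$ with
$\ell(x)\in\calh(L[[\eps]])$. Then $G$ normalises $\calh$. In
particular, $\calh$ is normal in $\hat G$.

\prf Fix $\nu$. Let $\rho$ be the representation of $G$ on
$\calo(\hat G)/{\mathfrak m}^\nu$ induced by conjugation, and let $W$ be
the image in this space of the ideal of $\calh$. We must show that $W$
is a subrepresentation.

As $\ell(x)$ is a point of $\calh$, $\rho(\ell(x))$ preserves
$L[[\eps]]\otimes_CW$. For $w\in W$ we have
$\Theta(\rho(x)w)=\rho(x)\rho(\ell(x))w$. It follows that
$\rho(x)(L\otimes_CW)$ is stable under all $\partial_\alpha$, and by
\ref{linear} it is defined over $C$. So the morphism $v\mapsto\rho(v)W$,
from $G$ to a Grassmannian, is constant on the locus of $x$ over $C$.
This locus is therefore contained in a coset of the reduced stabiliser
of $W$. By non-degeneracy, this stabiliser is $G$.
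\end{para}

\begin{para}\label{axdiff}{\bf Theorem}. Let $L$ be a Hasse field, let
$x\in G(L)$ be non-degenerate, and let $\calh$ be a formal subgroup of
$\hat G$ with $\ell(x)\in\calh(L[[\eps]])$. Then
$$\trdeg(C(x)/C)\geq\dim G-\dim\calh+\rk(x).$$

\prf Let $V$ be the locus of $x$ over $C$. Multiplying $x$ on the left
by a point of $G(C)$ does not change $\ell(x)$, so we may assume that
$1\in V$. Let $F=C(x)$, choose $u$ as in \ref{cocycle}, and let
$\psi=x^{-1}\tau_\xi(x)$. By (\ref{chain}), $\psi(\delta)=\ell(x)$. By
\ref{normal}, Theorem \ref{main} applies and gives a formal subgroup
$\calj$. It suffices to show that $\calj=\hat G$.

Lemma \ref{normal}, applied to $\calj$ and the Hasse field
$(F,\tau_\xi)$, shows that $G$ normalises $\calj$. Let $U$ be a dense
affine open subset of $V$ on which $u$ defines an \'etale map to affine
space. Then $\tau_\xi$ sends $C[U]$ into $C[U][[\xi]]$. Evaluating the
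coefficients at $v\in U(C)$ identifies $\Spf C[[\xi]]$ with the
completion $\hat V_v$ of $V$ at $v$. From $\psi\in\calj(F[[\xi]])$ we
therefore get
$$\hat V_v\subseteq v\calj\qquad\hbox{for all }v\in U(C).$$
The variety $V$ is irreducible, contains $1$ and generates $G$. Hence
the product map $U^N\to G$ is dominant for some $N$. It is then flat at
some closed point $(v_1,\ldots,v_N)$, and so induces a dominant morphism
from $\prod_i\hat V_{v_i}$ to the completion of $G$ at $v_1\cdots v_N$.
This morphism factors through
$v_1\calj\cdots v_N\calj=v_1\cdots v_N\calj$. Thus $\calj=\hat G$.
\end{para}

\begin{para}\label{ax}{\bf Theorem}. Let $\calh$ be a formal subgroup of
$\hat G$, and $\calk$ an integral closed formal subscheme of $\calh$,
with Zariski closure $V$ in $G$. If
$\dim\calk>\dim V+\dim\calh-\dim G$, then $V$ is contained in a proper
algebraic subgroup of $G$.

\prf Let $R=\calo(\calk)$ and $r=\dim R$. The domain $R$ is finite over
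a subring $C[[t_1,\ldots,t_r]]$. For some $a$, it therefore embeds over
this subring in $L=({\rm Frac}\,C[[s_1,\ldots,s_r]])^s$, where
$s_i^{p^a}=t_i$. By \ref{examples}(1) and \ref{sett}, $L$ is a Hasse
field with $\Theta(s)=s+\eps$. Let $x\in\calh(R)\subseteq G(L)$ be the
tautological point. Its locus over $C$ is $V$, and $1\in V$. So $x$ is
non-degenerate unless $V$ lies in a proper algebraic subgroup. By
\ref{axdiff}, it is enough to show that $\rk(x)=r$ and that $\ell(x)$ is
a point of $\calh$.

Let $Q$ be a power of $p$, and $R^Q$ the ring of $Q$-th powers of
elements of $R$. Modulo $(\eps)^Q$, the map $\Theta$ is the identity on
$R^Q$. Write $x$ in affine coordinates centred at $1$. Since $C$ is
perfect, $R=R^Q[x]$. Hence $\eps_i^{p^a}=\Theta(t_i)-t_i$ belongs to the
ideal $(\Theta(x)-x)+(\eps)^Q$. This holds for every $Q$, so
$\eps_i^{p^a}\in(\Theta(x)-x)$, and $\rk(x)=r$.

The ring $R'=R\otimes_{R^Q}R$ is finite over $R$, and the kernel $I$ of
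the multiplication map $R'\to R$ is nilpotent. So $R'$ is a complete
local ring, and $(x\otimes1)^{-1}(1\otimes x)\in\calh(R')$. This point
is trivial modulo $I$, so it factors through a finite closed subscheme
of $\calh$. Its image under the homomorphism
$$R'\to L[\eps]/(\eps)^Q,\qquad b\otimes c\mapsto b\,\Theta(c),$$
is $\ell(x)$ modulo $(\eps)^Q$. As $Q$ is arbitrary,
$\ell(x)\in\calh(L[[\eps]])$.
\end{para}

\begin{para}\label{isog}{\bf Corollary}. Let $A$ and $A'$ be semiabelian
varieties over $C$, such that no non-zero quotient of $A'$ is isogenous
to a subquotient of $A$. Let $\varphi:\hat A\to\hat A'$ be a formal
homomorphism, and $x\in\hat A(C[[t_1,\ldots,t_r]])$. If $\varphi(x)$
lies in no proper algebraic subgroup of $A'$, then
$$\trdeg(C(x,\varphi(x))/C)\geq\dim A'+\rk(x).$$

\prf The locus of $(x,\varphi(x))$ contains the origin, so it generates
a connected subgroup $G$ of $A\times A'$, in which this point is
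non-degenerate. The group $G$ projects onto $A'$, and onto a subgroup
$B$ of $A$. The quotient of $A'$ by $G\cap(0\times A')$ is isogenous to
a quotient of $B$, so it is trivial. Hence $G=B\times A'$. Apply
\ref{axdiff}, taking for $\calh$ the graph of the restriction of
$\varphi$ to $\hat B$.

\medskip
This applies for instance to a formal isogeny between powers of two
non-isogenous simple abelian varieties with the same Newton polygon,
whatever that polygon is.
\end{para}

\section{Periods of ordinary abelian varieties}

We now turn to abelian varieties which need not be defined over $C$. The
relevant cocycles are then only defined over an infinite separable
extension, which is why such extensions were allowed in \ref{cocycle}.
In this section, $L$ is a separably closed Hasse field.

\begin{para}{\bf Notation}. For a field $M$ of characteristic $p$, let
$$\widehat M=\varprojlim_\nu M^\times/(M^\times)^{p^\nu}.$$
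This is a $\zee_p$-module, which we write additively. It is torsion
free, because $M^\times$ has no $p$-torsion. The class of
$a\in M^\times$ is denoted by $[a]$.
\end{para}

\begin{para}\label{kummer}{\bf Proposition}. Let $F\subseteq L$ be as in
\ref{cocycle}. The kernel of $\widehat F\to\widehat L$ has
$\zee_p$-rank at most $\trdeg(F/C)-\rk(F)$.

\prf Let $\kappa\in\widehat F$ be represented by a sequence $(a_\nu)$ in
$F^\times$. If $a$ is a $p^\nu$-th power, then $\tau_\xi(a)/a\equiv1$
modulo $(\xi)^{p^\nu}$. Hence
$$\psi_\kappa=\lim_\nu\tau_\xi(a_\nu)/a_\nu\in1+(\xi)F[[\xi]]$$
is well defined, and is $\zee_p$-linear in $\kappa$. Being a limit of
cocycles, it is a cocycle with values in $\hat\Gm$.

The map $\kappa\mapsto\psi_\kappa$ is injective. Indeed, if
$\kappa\neq0$, take the least $\nu$ such that $a_\nu$ is not a
$p^\nu$-th power. Then $a_\nu=b^{p^{\nu-1}}$ with $b\notin F^p$. As $u$
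is a $p$-basis of $F$, the series $\tau_\xi(b)/b$ has a non-zero linear
term. So $\psi_\kappa\not\equiv1$ modulo $(\xi)^{p^\nu}$.

If $\kappa$ vanishes in $\widehat L$, then $a_\nu\in L^{p^\nu}$ for all
$\nu$, and (\ref{chain}) gives
$\psi_\kappa(\delta)=\lim\Theta(a_\nu)/a_\nu=1$. Let
$\kappa_1,\ldots,\kappa_m$ be such elements, with
$m>\trdeg(F/C)-\rk(F)$. By Theorem \ref{main} with $\calh$ trivial, the
cocycle $(\psi_{\kappa_1},\ldots,\psi_{\kappa_m})$ takes its values in a
proper formal subgroup $\calj$ of $\hat\Gm^m$.

The subgroup scheme $\calj\cap\mu_{p^\nu}^m$ of the diagonalisable group
$\mu_{p^\nu}^m$ is cut out by a group of characters
$N_\nu\subseteq(\zee/p^\nu\zee)^m$. Each $N_{\nu+1}$ maps onto $N_\nu$,
and some $N_\nu$ is non-zero. So there is a non-zero
$c\in\varprojlim N_\nu\subseteq\zee_p^m$, and the corresponding
character of $\hat\Gm^m$ is trivial on $\calj$. Then
$\prod_i\psi_{\kappa_i}^{c_i}=1$, whence $\sum_ic_i\kappa_i=0$.
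\end{para}

\begin{para}\label{pairing}{\bf Definition of periods}. Let $A$ be an
ordinary abelian variety of dimension $g$ over a separably closed field
$M$, and $A_\nu=A^{(p^\nu)}$. The kernel of the Frobenius isogeny
$\Fr^\nu:A\to A_\nu$ is isomorphic to $\mu_{p^\nu}^g$, and the
Verschiebung $\Ver:A_{\nu+1}\to A_\nu$ is \'etale. Put
$$X=\varprojlim\Hom(\ker\Fr^\nu,\Gm),\qquad
\tilde A(M)=\varprojlim\,(A_\nu(M),\Ver),$$
and let $T$ be the kernel of $\tilde A(M)\to A(M)$. Both $T$ and $X$ are
free $\zee_p$-modules of rank $g$, and do not change when $M$ is
enlarged. The maps $\Fr^\nu$ identify $\varprojlim A[p^\nu](M^{alg})$
with $T$, and Cartier duality identifies $X$ with the module $T$ of the
dual abelian variety.

Let $\tilde y=(y_\nu)\in\tilde A(M)$ and $\chi=(\chi_\nu)\in X$. The
fibre of $\Fr^\nu$ over $y_\nu$ is a torsor under $\ker\Fr^\nu$. Pushing
it out along $\chi_\nu$ gives a class in
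$H^1_{\rm fppf}(M,\mu_{p^\nu})=M^\times/(M^\times)^{p^\nu}$. These
classes are compatible, since multiplication by $p$ sends the fibre over
$y_{\nu+1}$ to the fibre over $y_\nu$. They define an element
$$\la\tilde y,\chi\ra\in\widehat M.$$
This pairing is biadditive, and $\zee_p$-linear in $\chi$ and in
$\tilde y\in T$. Its formation commutes with embeddings of separably
closed fields.

When $M=L$ and $y\in A(L)$, we call $q\in L^\times$ a {\em period of
$(A,y)$} if $[q]=\la\tilde y,\chi\ra$ in $\widehat L$ for some
$\chi\in X$ and some $\tilde y$ with $y_0=y$. Examples will be given in
section 4.
\end{para}

\begin{para}\label{galois}{\bf The Galois action}. Let $K\subseteq L$ be
finitely generated over $C$, and $F=K^s\subseteq L$. Given finitely many
objects defined over $K$, choose a tuple $z$ with $K=C(z)$ such that
they are defined over $\ffi_p(z)$. Let $C_0\subset C$ be a finitely
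generated field of definition of the locus of $z$ over $C$, and put
$K_0=C_0(z)$.
\begin{enumerate}
\item Every $\sigma\in\Gal(K_0^s/K_0)$ extends to an automorphism of
$F$. Indeed, $\sigma$ extends to $K_0^{alg}$, and its restriction to
$C_0^{alg}$ extends to an automorphism of $C$. The fields $K_0^{alg}$
and $C$ are free, hence linearly disjoint, over $C_0^{alg}$. So these
two automorphisms have a common extension to $K^{alg}$. It stabilises
$K=K_0C$, and therefore $F$.
\item Let $A$ be an ordinary abelian variety over $K_0$. It extends to
an abelian scheme with ordinary fibres over some normal $\ffi_p$-variety
$S$ with function field $K_0$, and the Galois modules $T$ and $X$ are
unramified on $S$. Let $s\in S$ be a closed point, whose residue field
has $Q$ elements. The eigenvalues on $T$ and on $X$ of a Frobenius
element at $s$ are roots of the characteristic polynomial of the
Frobenius endomorphism of $A_s$. By Weil's theorem, all their complex
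absolute values equal $Q^{1/2}$. So this element does not have the
eigenvalue $1$ on $X$, nor on $T\otimes X$.
\item Let $y\in A(K_0)$, and let $q\in K_0$ be a period of $(A,y)$,
given by $\tilde y$ and $\chi$. As $\Ver$ is \'etale,
$\tilde y\in\tilde A(F)$. So $\kappa=\la\tilde y,\chi\ra$ makes sense in
$\widehat F$, and $\kappa-[q]$ lies in the kernel of
$\widehat F\to\widehat L$. For $\sigma\in\Aut(F/K_0)$ we have
$$\sigma[q]=[q],\qquad\sigma\kappa=\la\sigma\tilde y,\sigma\chi\ra,
\qquad\sigma\tilde y-\tilde y\in T.$$
\end{enumerate}
\end{para}

\begin{para}\label{periods}{\bf Theorem}. Let $K\subseteq L$ be finitely
generated over $C$, let $A$ be an ordinary abelian variety over $K$, and
$y_1,\ldots,y_m\in A(K)$. For each $i$, let $q_i\in K$ be a period of
$(A,y_i)$. If $q_1,\ldots,q_m$ are multiplicatively independent modulo
$C^\times$, then
$$\trdeg(K/C)\geq m+\rk(K).$$

\prf Take $K_0$, $F$ and $\kappa_i=\la\tilde y_i,\chi_i\ra$ as in
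\ref{galois}. By Proposition \ref{kummer}, it suffices to show that the
elements $\kappa_i-[q_i]$ of $\widehat F$ are linearly independent over
$\zee_p$. Suppose that
$$\sum_ic_i\kappa_i=\sum_ic_i[q_i],\qquad c_i\in\zee_p.$$
Let $\sigma\in\Aut(F/K_0)$ extend a Frobenius element as in
\ref{galois}(2). Let $P_1$ and $P_2$ be its characteristic polynomials
on $X$ and on $T\otimes X$, and let $W\subseteq\widehat F$ be the image
of $T\otimes X$ under the pairing. Then $P_2(\sigma)W=0$. By
\ref{galois}(3), the map $\chi\mapsto\la\tilde y_i,\chi\ra$ commutes
with $\sigma$ modulo $W$, so that $P_1(\sigma)\kappa_i\in W$. Thus
$P_2(\sigma)P_1(\sigma)$ kills the left-hand side of our relation. It
multiplies the right-hand side by $P_2(1)P_1(1)\neq0$. Hence
$\sum_ic_i[q_i]=0$ in $\widehat F$. Since $F/K$ is separable,
$K\cap F^{p^\nu}=K^{p^\nu}$, and the same equality holds in
$\widehat K$.

The group $K^\times/C^\times$ embeds in the group of divisors of a
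normal projective model of $K/C$. So there is a homomorphism
$K^\times\to\zee^N$ which sends the $q_i$ to linearly independent
vectors. It extends to a $\zee_p$-linear map $\widehat K\to\zee_p^N$,
and these vectors remain independent over $\zee_p$. Therefore all $c_i$
are $0$.
\end{para}

For elliptic curves, a condition on pairs is enough.

\begin{para}\label{elliptic}{\bf Theorem}. Let $K\subseteq L$ be
finitely generated over $C$, and let $E_1,\ldots,E_m$ be ordinary
elliptic curves over $K$, pairwise non-isogenous over $K^{alg}$. For
each $i$, let $q_i\in K\setminus C$ be a period of $(E_i,0)$. Then
$\trdeg(K/C)\geq m+\rk(K)$.

\prf Take $K_0$, $F$ and $\kappa_i$ as in \ref{galois}. An element of
$\bigcap_\nu L^{p^\nu}$ is fixed by $\Theta$, so $[q_i]\neq0$ in
$\widehat L$. Hence $\kappa_i\neq0$. As $E_i$ is its own dual,
$\Gal(K_0^s/K_0)$ acts on its modules $T$ and $X$ by the same character
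$\rho_i$. So $\Aut(F/K_0)$ acts on $\kappa_i$ by $\rho_i^2$.

\smallskip\noindent
{\bf Claim}. The characters $1,\rho_1^2,\ldots,\rho_m^2$ are distinct.

By \ref{galois}(2), $\rho_i^2\neq1$. Suppose that $\rho_i^2=\rho_j^2$.
Then $\rho_i=\rho_j$ over a separable extension $K_1$ of $K_0$ of degree
at most $2$. Choose a normal model of $K_1$ over which both curves have
good ordinary reduction. At a closed point with residue field of size
$Q$, the two reductions have a common Frobenius eigenvalue $\alpha$,
hence the same trace $\alpha+Q/\alpha$. By the Chebotarev density
theorem \cite{S}, for a prime $l\neq p$ the representations $V_l(E_i)$
and $V_l(E_j)$ of $\Gal(K_1^s/K_1)$ have the same character. We now use
the theorem of Zarhin and Mori (see \cite{Z}): for abelian varieties
$A,B$ over a finitely generated field of characteristic $p$, the
representation $V_l(A)$ is semisimple, and
$\Hom(A,B)\otimes\rat_l=\Hom_{\Gal}(V_l(A),V_l(B))$. It shows that $E_i$
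and $E_j$ are isogenous, so $i=j$.

\smallskip
By \ref{galois}(1), these characters remain distinct on $\Aut(F/K_0)$,
so their eigenspaces in $\widehat F\otimes_{\zee_p}\rat_p$ are
independent. A relation $\sum_ic_i\kappa_i=\sum_ic_i[q_i]$ therefore
forces $c_i\kappa_i=0$, and so $c_i=0$, for every $i$. We conclude by
\ref{kummer}.
\end{para}

\section{Applications to uniformisation and to the modular function}

\begin{para}\label{known}{\bf Known facts}. In \ref{known} --
\ref{modular}, $L$ is a Hasse field which is complete for a non-trivial
non-archimedean absolute value, for instance the field of
\ref{examples}(2). Periods are taken in $L^s$.
\begin{enumerate}
\item (\cite{BL}) If $A$ is an abelian variety of dimension $g$ over $L$
with split totally toric reduction, there is a surjective \'etale
homomorphism of rigid analytic groups $\pi:\Gm^g\to A$ whose kernel is a
lattice. It is compatible with extension of the complete field $L$.
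\item (\cite{T}) For $q\in L$ with $0<|q|<1$, the Tate curve
$E_q=\Gm/q^\zee$ has invariant $J(q)$. The curves $E_q$ and $E_{q'}$ are
isogenous over $L^{alg}$ if and only if $q^a=q'^b$ for some positive
integers $a,b$.
\end{enumerate}
\end{para}

\begin{para}\label{unif}{\bf Lemma}. Let $A$ and $\pi$ be as in
\ref{known}(1). Then $A$ is ordinary, and every coordinate of a point
$z\in\Gm^g(L)$ is a period of $(A,\pi(z))$.

\prf Let $\pi_\nu:\Gm^g\to A_\nu$ be the $\nu$-th Frobenius twist of
$\pi$. The Frobenius isogeny of $\Gm^g$ is the $p$-th power map $[p]$,
so $\Fr^\nu\circ\pi=\pi_\nu\circ[p^\nu]$. Being \'etale, $\pi$ induces
an isomorphism $\mu_{p^\nu}^g\to\ker\Fr^\nu$. Thus $A$ is ordinary, and
the coordinate functions give elements $\chi_1,\ldots,\chi_g$ of $X$.
From
$$\Ver\circ\pi_{\nu+1}\circ[p]=\Ver\circ\Fr\circ\pi_\nu
=\pi_\nu\circ[p]$$
and the surjectivity of $[p]$ on $L^{alg}$-points, we see that
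$\tilde y=(\pi_\nu(z))_\nu$ belongs to $\tilde A(L^s)$. The map $\pi$
sends the fibre of $[p^\nu]$ over $z$ to the fibre of $\Fr^\nu$ over
$\pi_\nu(z)$. It is equivariant, and so is an isomorphism of torsors.
The first torsor is that of the $p^\nu$-th roots of the coordinates
$z_j$ of $z$. Hence $\la\tilde y,\chi_j\ra=[z_j]$.
\end{para}

\begin{para}\label{schanuel}{\bf Theorem}. Let $K\subseteq L$ be
finitely generated over $C$, and let $A$ be an abelian variety over $K$
such that $A_L$ has split totally toric reduction. Let $Z$ be a finite
subset of $\Gm^g(K)$ with $\pi(Z)\subseteq A(K)$, and let $m$ be the
rank of the subgroup of $K^\times/C^\times$ generated by the coordinates
of the points of $Z$. Then $\trdeg(K/C)\geq m+\rk(K)$.

\prf Choose $m$ of these coordinates which are multiplicatively
independent modulo $C^\times$, and apply \ref{unif} and \ref{periods}.
\end{para}

\begin{para}\label{logs}{\bf Corollary}. Let $k$ be a global function
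field, and $A$ an abelian variety of dimension $g$ over $k$ with split
totally toric reduction at a place $v$. Let
$\pi:\Gm^g(k_v^{alg})\to A(k_v^{alg})$ be its uniformisation. Then any
multiplicatively independent family of coordinates of points of
$\pi^{-1}(A(k^{alg}))$ is algebraically independent over $k$.

\prf We may assume that the family is taken from a finite set $Z$ of
such points, and that it is a maximal multiplicatively independent
family of their coordinates. Call it $q_1,\ldots,q_m$. Then $k(Z)$ is
algebraic over $k(q_1,\ldots,q_m)$.

The field $k_v(Z)$ is a Laurent series field over a finite field, so it
embeds continuously in $L=C((t))$, where $C=\ffi_p^{alg}$. As $C^\times$
is a torsion group, the $q_i$ are multiplicatively independent modulo
$C^\times$. Let $K$ be the compositum of $C$ and $k(Z,\pi(Z))$. Then
$\rk(K)=1$, and \ref{schanuel} gives
$$1+\trdeg(k(q_1,\ldots,q_m)/k)=\trdeg(K/C)\geq m+1.$$
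\end{para}

\begin{para}\label{modular}{\bf Theorem}. Let
$q_1,\ldots,q_m\in L\setminus C$ satisfy $0<|q_i|<1$, and assume that
$q_i^a\neq q_j^b$ for all $i\neq j$ and all positive integers $a,b$.
Then
$$\trdeg\bigl(C(q_1,\ldots,q_m,J(q_1),\ldots,J(q_m))/C\bigr)\geq
m+\rk(q_1,\ldots,q_m).$$

\prf Let $K$ be the field on the left. Let $E_i$ be an elliptic curve
over $K$ with invariant $J(q_i)$. As $|J(q_i)|>1$, this invariant is
neither $0$ nor $1728$, and $E_i$ is isomorphic to $E_{q_i}$ over $L^s$.
By \ref{unif} with $z=q_i$, the curve $E_i$ is ordinary and $q_i$ is a
period of $(E_i,0)$. By \ref{known}(2), the $E_i$ are pairwise
non-isogenous. Theorem \ref{elliptic} gives the result.

\medskip
The statement in the introduction is the case where $L$ is the field of
\ref{examples}(2).
\end{para}

\begin{para}\label{bertrand}{\bf Corollary}. Let $k$ be a global
function field, $v$ a place of $k$, and let
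$q_1,\ldots,q_m\in k_v^{alg}$ be pairwise multiplicatively independent,
with $0<|q_i|<1$. Then at least $m$ of the $2m$ elements $q_i$, $J(q_i)$
are algebraically independent over $k$. In particular, if the $q_i$ are
algebraic over $k$, then the $J(q_i)$ are algebraically independent over
$k$. If the $J(q_i)$ are algebraic over $k$, then the $q_i$ are
algebraically independent over $k$.

\prf Embed $k_v(q_1,\ldots,q_m)$ in $\ffi_p^{alg}((t))$ as in
\ref{logs}. By \ref{modular}, the $2m$ elements generate a field of
transcendence degree at least $m+1$ over $\ffi_p$, while
$\trdeg(k/\ffi_p)=1$.
\end{para}

\begin{para}{\bf Serre--Tate parameters}. Let $R=C[[t_1,\ldots,t_r]]$,
with maximal ideal $\mathfrak m$, and let $A$ be an abelian scheme over
$R$ with ordinary special fibre. The modules $T$ and $X$ are constant
over $R$. For $\tilde y\in T$ the torsors of \ref{pairing} are therefore
defined over $R$, and $\la\tilde y,\chi\ra$ comes from an element of
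$$\varprojlim R^\times/(R^\times)^{p^\nu}=1+{\mathfrak m}.$$
Up to a sign convention, these elements are the Serre--Tate parameters
of $A$ (see \cite{Ka}). They are thus periods of $(A,0)$ in
$({\rm Frac}\,R)^s$, and Theorems \ref{periods} and \ref{elliptic} apply
to them. So our inequalities hold at the ordinary points of the moduli
space as well as at the cusp.
\end{para}

\begin{para}{\bf Concluding remarks}. The bound in \ref{modular} is
attained when the $q_i$ are polynomials in $t_1,\ldots,t_r$ whose
Jacobian matrix has rank $r$. In contrast with \cite{PT}, it cannot be
improved by adding derivatives of $J$: since the Hasse invariant has
$q$-expansion $1$, the series $q\,dJ/dq$ is algebraic over $\ffi_p(J)$.

In \ref{logs} and \ref{bertrand} it matters that the points lie in a
finite extension of $k_v$. The completion of $k_v^{alg}$ is perfect, so
it carries no non-trivial Hasse derivation, and our argument does not
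apply to arbitrary elements of that field.
\end{para}

\end{document}
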